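# Random codes are optimal to all orders: Zador's bound, partial coverings and the Conway–Sloane conjecture in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an arrangement of equal balls of density $\lambda$ in $\mathbb R^d$ leaves uncovered at least a fraction $e^{-\lambda}-O(d^{-M})$ of space, for every $M$. It follows that Zador's random-coding upper bound on the optimal quantization constant is exact to every order in $1/d$. This proves the Conway–Sloane conjecture in all sufficiently large dimensions and, with a theorem of Ordentlich, shows that lattice quantizers are optimal to all orders. A spherical version shows that random codes are optimal to all orders for the equal-energy Gaussian channel and for the Gaussian source.

## 1. Introduction

Let $X$ be uniform on $[0,1]^d$, and let $V_n$ be the least value of $\mathbb E|X-\hat X|^\alpha$ over quantizers $\hat X$ with $n$ values. Zador's constant is $C_{d,\alpha}=\lim_n n^{\alpha/d}V_n$. With $\kappa_d$ the volume of the unit ball, Zador [1] proved

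$$
\frac{d}{d+\alpha}\,\kappa_d^{-\alpha/d}\ \le\ C_{d,\alpha}\ \le\ Z_{d,\alpha}:=\Gamma\Big(1+\frac\alpha d\Big)\kappa_d^{-\alpha/d}. \tag{1.1}
$$

The lower bound treats the cells as disjoint balls. The upper bound comes from a random codebook. Riegler, Koliander and Bölcskei [2] extended both bounds to general random variables, with the same factors $d/(d+\alpha)$ and $\Gamma(1+\alpha/d)$. In high dimension the bounds differ by $1-\gamma$ nats per block, where $\gamma$ is Euler's constant. We determine which one is correct.

### Previous results

*Quantization.* Put $G_d=C_{d,2}/d$. Its value is known only for $d\le2$. Gersho [3] conjectured that optimal quantizers have congruent cells, as lattice quantizers do. Conway and Sloane [4] conjectured a lower bound $G_d\ge CS_d$, recalled in §5. Ordentlich [5] proved that some lattice has normalized second moment at most $Z_{d,2}/d+e^{-\Omega(d)}$, and that $CS_d$ is within $O(d^{-2}\log^2d)$ of $Z_{d,2}/d$. To my knowledge, even the coefficient of $1/d$ in $G_d$ was unknown.

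*Partial coverings.* Random balls of density one cover a fraction $1-1/e$ of space. Erdős, Few and Rogers [6] proved that in high dimension equal balls of density one cover at most about $0.92334$. Hoehner and Kur [7] asked whether $1-1/e$ is asymptotically optimal for $N$ spherical caps of measure $1/N$. They proved this for antipodal configurations with $\log N=o(\sqrt d)$. Mulgund's simplex theorem [8] removes antipodality in that range (see §6), but the comparison with Gaussian half-spaces breaks down for larger $N$ [7].

*Gaussian coding.* For the Gaussian channel, the optimal $\log N$ at fixed error probability and blocklength $n$ is known up to $O(1)$ [9, 10]. This corresponds to an uncertainty of order $n^{-1/2}$ in the error probability. The known expansions for the Gaussian source also stop before the constant term [11].

### New results

The density of a periodic family of balls is the mean number of balls containing a point. Measure on the sphere $S^d$ is normalized.

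**Theorem 1.** *Fix $L,M\ge1$ and let $d\ge d_0(L,M)$.*

*(a) A periodic family of balls in $\mathbb R^d$ of density $\lambda$, whose radii differ by a factor at most $L$, leaves uncovered at least a fraction $e^{-\lambda}-d^{-M}$ of space.*

*(b) The same holds for a finite family of caps on $S^d$ of total measure $\lambda$, if their angular radii $\theta_a<\pi/2$ satisfy $\rho/L\le\tan\theta_a\le\rho$ for some $\rho\le d^{1/3}$.*

Independent random placement leaves at most $e^{-\lambda}$ uncovered on average, so the theorem is sharp up to $d^{-M}$.

**Theorem 2.** *Fix $\alpha,M>0$ and let $d\ge d_0(\alpha,M)$. Every discrete quantizer of the uniform variable $X$ on $[0,1]^d$ satisfies*

$$
\mathbb E|X-\hat X|^\alpha\ \ge\ (1-d^{-M})\,Z_{d,\alpha}\,e^{-\alpha H(\hat X)/d},
$$

*where $H$ is entropy. In particular, $(1-d^{-M})Z_{d,\alpha}\le C_{d,\alpha}\le Z_{d,\alpha}$.*

**Corollary 3.** *For every $M$,*

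$$
G_d=\frac{\Gamma(1+d/2)^{2/d}\,\Gamma(1+2/d)}{\pi d}+O(d^{-M}).
$$

*The best lattice quantizer has normalized second moment $G_d+O(d^{-M})$. The Conway–Sloane conjecture holds for all sufficiently large $d$.*

For $\alpha\ge1$, a random variable with density $f$ on a compact Riemannian $d$-manifold has quantization coefficient $C_{d,\alpha}\|f\|_{d/(d+\alpha)}$ [12]. Theorem 2 therefore determines all these coefficients to every order. For uniform distributions on such manifolds, it is the random-coding bound of [2] that is sharp.

**Theorem 4.** *(a) As $d,N\to\infty$ in any manner, the largest measure covered by $N$ caps of measure $1/N$ on $S^d$ tends to $1-1/e$.*

*(b) Let $n\ge n_0(M)$ and $N\ge\exp(n^{1/3})$. On the Gaussian channel of blocklength $n$, every code with $N$ codewords of equal energy has average error probability at least that of Shannon's random spherical ensemble of the same size and energy, minus $n^{-M}$.*

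*(c) Fix $0<D_0<1$ and $R_0,M>0$. Let $n$ be large, $N\le e^{R_0n}$ and $X\sim N(0,I_n)$. For every codebook $(c_i)$ of size $N$, some ensemble of $N$ i.i.d. rotation-invariant codewords has excess-distortion probability at most $\mathbb P(\min_i|X-c_i|^2>nD_0)+n^{-M}$.*

We do not estimate the thresholds $d_0$. We also do not settle the Conway–Sloane conjecture in small dimensions or Gersho's conjecture in its exact form.

### Method

Perturb the balls by independent Brownian motions. After a short time the uncovered probability becomes $\mathbb Ee^{-\Lambda}$, where $\mathbb E\Lambda=\lambda$. This exceeds $e^{-\lambda}$ by a Jensen gap.

The time derivative of the uncovered probability is a sum over pairs of balls. Positively correlated pairs have a favourable sign, and negatively correlated pairs are very rare. The nearly orthogonal pairs are the difficulty. We show that their effect is essentially a polynomial in time, bounded on a long interval in terms of the Jensen gap. Over the short initial interval, this polynomial cannot use up the gap.

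The interpolation is in the spirit of Slepian [13]. The link between independent perturbations and Poisson statistics appears in [14]. Lemma 7(b) is an analogue of Talagrand's positivity principle [15]. The finite-difference argument in Lemma 10 is related to linear programming bounds for energy [16].

## 2. Reduction to a local statement

Put $K=\log d$ and $T=d^{1/4}$. A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(d^{-n})$ for every $n$. All estimates are uniform over the families of balls. Constants $c,C>0$ may depend on $L$, $M$ and fixed orders of differentiation.

**Proposition 5.** *Fix $L,M\ge1$ and let $d$ be large. Let $(B_a)_{a\in A}$ be a finite family of balls in $\mathbb R^d$ with centres $c_a$ and radii $r_a$ such that*

$$
d/L\le r_a\le Ld,\qquad 0\le|c_a|^2-r_a^2\le2Td. \tag{2.1}
$$

*Let $W\sim N(0,TI_d)$, $\pi_a=\mathbb P(W\in B_a)$ and $\lambda=\sum_a\pi_a$. Then $\mathbb P(W\notin\bigcup_aB_a)\ge e^{-\lambda}-d^{-M}$.*

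**Proof of Theorem 1 from Proposition 5.** We may assume $\lambda\le MK$. In each case we construct a uniform point $X$ and a base point $Y$ such that, given $Y$, the point $X$ has coordinates $W\sim N(0,TI_d)$. Call a member of the family *admissible* if in these coordinates it is a ball satisfying (2.1), with $2L$ in place of $L$. We will check:

$(*)$ Given that $X$ lies in a particular member, that member is admissible except with negligible probability.

This suffices. Let $\lambda(Y)$ be the sum of the conditional probabilities of the admissible members, so that $\mathbb E\lambda(Y)\le\lambda$. Proposition 5, applied with $M+1$, and Jensen's inequality give

$$
\mathbb P(X\text{ uncovered})\ge\mathbb Ee^{-\lambda(Y)}-d^{-M-1}-\lambda\cdot\mathrm{negl}\ge e^{-\lambda}-d^{-M}.
$$

(a) Scale the largest radius to $d$. Take $Y$ uniform modulo the periods and $X=Y+W$. Then $X$, modulo the periods, is uniform and independent of $W$. If $X$ is uniform in $B_a$, then except with negligible probability

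$$
|Y-c_a|^2-r_a^2=\big(|X-c_a|^2-r_a^2\big)-2W\cdot(X-c_a)+|W|^2=O(K^2d)+O(K\sqrt T\,d)+(1+o(1))Td .
$$

This proves $(*)$.

(b) Take $Y$ uniform on $S^d$, $W\sim N(0,TI)$ in $Y^\perp$, and

$$
z=\frac{\rho W}{2d},\qquad X=\frac{(1-|z|^2)Y+2z}{1+|z|^2}.
$$

Then $X$ is uniform. Given $X$, the point $Y$ lies in a uniform direction at angle $\omega=2\arctan|z|$.

Let $X$ be uniform in a cap of radius $\theta$, and let $\beta,\beta'$ be the angles from its centre to $X,Y$. The density of $\beta$ is proportional to $\sin^{d-1}\beta$, whose logarithmic derivative is at least $(d-1)/\rho$. Also $\cos\beta'=\cos\beta\cos\omega+\zeta\sin\beta\sin\omega$, where $\zeta$ is a coordinate of a uniform unit vector in $\mathbb R^d$. Except with negligible probability,

$$
\theta-\beta\le K^2\rho/d,\qquad |\zeta|\le K/\sqrt d,\qquad \omega\sim\rho\sqrt{T/d}=o(1).
$$

In that event $\cos\beta'/\cos\theta=1-(1+o(1))\rho^2T/(2d)$. In the coordinate $W$ the cap is then a ball, whose radius $r$ and centre $c$ satisfy

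$$
r=\frac{2d}{\rho}\,\frac{\sin\theta}{\cos\theta+\cos\beta'}\sim\frac{d\tan\theta}{\rho},\qquad
|c|^2-r^2=\frac{4d^2}{\rho^2}\,\frac{\cos\theta-\cos\beta'}{\cos\theta+\cos\beta'}\sim Td .
$$

This proves $(*)$. ∎

## 3. Estimates for smoothed balls

Sections 3 and 4 prove Proposition 5. We may assume $\lambda\le MK$. Fix an even integer $k\ge16(M+1)$ and put

$$
\varepsilon=d^{-1/8},\qquad \ell=K^3,\qquad \delta=d^{-M-1},\qquad s_0=d^{-2M-6}.
$$

We write $u\lesssim v$ for $u\le K^Cv$, and $u=\tilde O(v)$ for $|u|\lesssim v$.

For $0<s\le T$ and $g\sim N(0,I_d)$, define

$$
p_a(s,x)=\mathbb P(x+\sqrt s\,g\in B_a),\qquad h_a=1-p_a,\qquad \Lambda=\sum_ap_a,\qquad \Phi=\prod_ah_a\le e^{-\Lambda}.
$$

For a function $u(s,x)$, let $\mathbb Eu$ denote its average over $x\sim N(0,(T-s)I_d)$. With $\mathcal L=\frac12\Delta-\partial_s$,

$$
\frac{d}{ds}\mathbb Eu=-\mathbb E\,\mathcal Lu,\qquad \mathcal Lp_a=0,\qquad \mathbb E\Lambda=\lambda. \tag{3.1}
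$$

We apply this only to smooth functions whose derivatives are bounded for $s\ge s_0$. Set

$$
t_a=\frac{|x-c_a|^2-r_a^2+sd}{2r_a\sqrt s},\quad v_a=\frac{x-c_a}{r_a},\quad \nu_a=\frac{|c_a|^2-r_a^2+Td}{2r_aT},\quad q_{ab}=\frac{c_a\cdot c_b}{r_ar_b}.
$$

By (2.1), $c\le\nu_a\le C$ and $q_{aa}=1+O(T/d)$. Call a pair of indices *close* if $q_{ab}>\varepsilon$, *neutral* if $|q_{ab}|\le\varepsilon$, and *opposed* if $q_{ab}<-\varepsilon$. These classes do not depend on $(s,x)$.

For fixed $s$ write $p_a=f_a(t_a)$, and put $p_a^{(n)}=s^{-n/2}f_a^{(n)}(t_a)$. Since $\nabla t_a=v_a/\sqrt s$ and $\nabla v_a=I/r_a$,

$$
\nabla^np_a=\sum p_a^{(n-i)}\;v_a^{\otimes(n-2i)}\otimes(I/r_a)^{\otimes i}. \tag{3.2}
$$

The sum is over partial matchings of the $n$ tensor slots, and $i$ is the number of matched pairs.

Let $\phi$ be the standard normal density and $Q$ its upper tail.

**Lemma 6.** *The function $f_a$ is decreasing. Uniformly for $0<s\le T$ and $|t|\le K\sqrt T$, and for each fixed $n\ge1$,*

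$$
f_a(t)\sim Q(t),\qquad 1-f_a(t)\sim Q(-t),\qquad f_a^{(n)}(t)=Q^{(n)}(t)+o\big((1+|t|)^{n-1}\phi(t)\big).
$$

*Proof.* Put $r=r_a$ and $u=|x-c_a|=(r^2-sd+2r\sqrt s\,t)^{1/2}$. Let $Y\sim\chi^2_{d-1}$ be the squared length of the component of $g$ orthogonal to $x-c_a$, and put $y=(r^2-sY)_+^{1/2}$. Then

$$
f_a(t)=\mathbb E_Y\Big[Q\Big(\frac{u-y}{\sqrt s}\Big)-Q\Big(\frac{u+y}{\sqrt s}\Big)\Big],
$$

which decreases with $u$.

In the stated range, $u/\sqrt s$ has $t$-derivative $1+O(KT/d)$, and its higher derivatives are $O(\sqrt T/d)$. The second $Q$-term and the event $|Y-d|>d^{2/3}$ contribute $O(e^{-cd^{1/3}})$ to $f_a$ and to each derivative. This error is harmless because $\phi(t)$ and $Q(\pm t)$ are at least $e^{-K^2T}$. Off that event,

$$
\frac{u-y}{\sqrt s}=\frac{2rt+\sqrt s\,(Y-d)}{u+y}=t+O(d^{-5/24}).
$$

Since $(1+|t|)d^{-5/24}=o(1)$, the assertions follow. ∎

In particular $\pi_a\sim Q(\nu_a\sqrt T)$. Hence

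$$
\pi_a\ge\frac2d\,e^{-\nu_a^2T/2}\ge e^{-CT},\qquad |A|\le e^{CT}. \tag{3.3}
$$

Let $\Omega=\{x:\ ||x|^2-(T-s)d|\le Td^{2/3}\}$. Its complement has probability at most $e^{-cd^{1/3}}$. On $\Omega$,

$$
\sqrt s\,t_a=\nu_aT-x\cdot c_a/r_a+O(d^{-1/12}),\qquad v_a\cdot v_b=q_{ab}+O(d^{-1/3}). \tag{3.4}
$$

Call $a$ *typical* at $(s,x)$ if $x\in\Omega$ and $|t_a-\nu_a\sqrt s|\le K$.

Put $\sigma=\min(1,\sqrt s)$. For typical $a$, the number $(1+|t_a|)/\sqrt s$ lies between $c/(K\sigma)$ and $CK/\sigma$. Since $\phi(t)\asymp(1+|t|)Q(t)Q(-t)$, Lemma 6 gives, for typical $a$ and $n\ge1$,

$$
|p_a^{(n)}|\lesssim\sigma^{-n}p_ah_a,\qquad -p_a^{(1)}\gtrsim\sigma^{-1}p_ah_a. \tag{3.5}
$$

If also $s\ge\ell$, then $t_a\sim\nu_a\sqrt s\to\infty$, so

$$
p_a^{(n)}\sim(-\nu_a)^np_a,\qquad p_a\le e^{-cs}. \tag{3.6}
$$

From now on $s_0\le s\le T/2$.

**Lemma 7.**

*(a) $\mathbb E\sum_{a\text{ atypical}}p_ah_a^{1/2}$ is negligible. If $s\ge\ell$, so is $\mathbb E\sum_{a\text{ atypical}}p_a$.*

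*(b) $\mathbb E\sum p_ap_b$, summed over opposed pairs of typical indices, is negligible.*

*(c) At $s=s_0$ we have $\sum_a\mathbb P(a\text{ typical})\le\delta$.*

*Proof.* Put $m=\nu_a\sqrt s$ and

$$
\xi_a=\exp\big(\nu_a\,x\cdot c_a/r_a-\nu_a^2T+\nu_a^2s/2\big).
$$

Then $\mathbb E\xi_a\sim e^{-\nu_a^2T/2}$, so $\mathbb E\xi_a\le d\pi_a$. By (3.4), $\xi_a\sim e^{-mt_a+m^2/2}$ on $\Omega$. Therefore, on $\Omega$,

$$
p_a\le2\xi_ae^{-(t_a-m)^2/2}\quad(0\le t_a\le K\sqrt T),\qquad p_a\le2\xi_ae^{-m^2/2}\quad(t_a<0). \tag{3.7}
$$

(a) It suffices to bound the contribution of each $a$ by $\pi_a\cdot\mathrm{negl}$.

- The cases $x\notin\Omega$ and $t_a>K\sqrt T$ contribute at most $e^{-cd^{1/3}}+e^{-K^2T/2}$. This suffices by (3.3).
- The case $0\le t_a\le K\sqrt T$ is covered by (3.7). So is the case $t_a<0$, $m\ge K/2$.
- In the remaining case $m<K/2$, which forces $s<\ell$. Atypicality then gives $t_a<-K/2$, so $h_a\le e^{-K^2/8}$. Now use $\mathbb Ep_a=\pi_a$.

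(b) By (3.7), an opposed pair contributes at most

$$
4\mathbb E\xi_a\xi_b=4\,\mathbb E\xi_a\,\mathbb E\xi_b\;e^{\nu_a\nu_bq_{ab}(T-s)}\le4d^2\pi_a\pi_b\,e^{-c\varepsilon T}.
$$

Sum over pairs and use $\varepsilon T=d^{1/8}$.

(c) Let $x_1=x\cdot c_a/|c_a|$. If $a$ is typical at time $s_0$, then $x_1=\nu_aT+o(1)$ by (3.4). In this range the density of $x_1$ is at most $d\pi_a$, and $\partial t_a/\partial x_1\le-1/(2\sqrt{s_0})$. Conditioning on the other coordinates gives $\mathbb P(a\text{ typical})\le4K\sqrt{s_0}\,d\pi_a$. ∎

We also need a crude bound valid for all indices. An $n$-th partial derivative of $p_a$ is $s^{-n/2}$ times the integral of a Hermite polynomial in $g$ over the event $x+\sqrt s\,g\in B_a$. The same holds for $h_a$ with the complementary event. Splitting at $|g|=d$ gives

$$
|\nabla^np_a|\le d^C(p_ah_a+e^{-d})\qquad(n\ge1). \tag{3.8}
$$

**Discarding rule.** Let $w=\Phi$, or let $s\ge\ell$ and $w=\mathbf 1\{\Lambda\le2K^2\}$. Consider a sum over $n$-tuples of indices, with $n$ fixed, whose terms are bounded by $d^C(w\prod p_a+e^{-d})$. The product is over the distinct indices of the tuple. *Up to an error of negligible $L^1$ norm, we may delete all terms containing an atypical index or an opposed pair. If $w=\Phi$, we may also restrict to $\Lambda\le K^2$.*

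Indeed, the $e^{-d}$ terms are negligible by (3.3). Fix the offending index $a$, or the offending pair. Summing over the other indices gives a factor at most $C(1+\Lambda)^n$. For the second weight this is $\tilde O(1)$, and for the first we have $\Phi(1+\Lambda)^n\le Ch_a^{1/2}$. Now apply Lemma 7(a,b). Finally, $\Phi(1+\Lambda)^n$ is negligible when $\Lambda>K^2$.

By (3.8), the rule applies to all the sums of derivatives below.

**Lemma 8.** *Take a fixed loopless multigraph without isolated vertices, with vertices labelled by typical indices, possibly repeated. Place $\nabla^np_a$ at each vertex of degree $n$ and label $a$, and contract along the edges. The result is*

$$
\tilde O\Big(\prod_{\text{vertices}}p_ah_a\prod_{\text{edges }ab}\sigma^{-2}\big(|q_{ab}|+d^{-1/3}\big)\Big).
$$

*Moreover, if $s\ge\ell$ and $a,b$ are typical, then $\langle\nabla^kp_a,\nabla^kp_b\rangle\ge-Cd^{-k/2}p_ap_b$.*

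*Proof.* Insert (3.2) at every vertex. The matchings join the edges into paths and cycles.

A path with one edge $ab$ contributes $v_a\cdot v_b$. A path with $j\ge2$ edges contains $j-1$ factors $I/r_a$. A cycle has $j\ge2$ edges, $j$ such factors and one trace. In both of the latter cases the contribution is $O(d^{1-j})=O(d^{-j/2})$. The first claim now follows from (3.4) and (3.5).

For the second, put $z=v_a\cdot v_b$. By (3.6), and since $k$ is even, the term without matchings is at least $cp_ap_bz^k$. Every other term is $O(p_ap_b|z|^{k-j}d^{-j/2})$ for some $2\le j\le k$. Young's inequality finishes the proof. ∎

## 4. Proof of Proposition 5

### 4.1 A hierarchy of differential equations

Give each factor $h_a$ of $\Phi$ its own space variable, with gradient $\nabla_a$. For unordered pairs $e_i=\{a_i,b_i\}$ with $a_i\ne b_i$, define

$$
\Phi[e_1,\dots,e_j]=\Big(\prod_{i=1}^j\nabla_{a_i}\!\cdot\nabla_{b_i}\Big)\prod_ah_a ,
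$$

where all variables are set equal to $x$ after differentiating. All spatial derivatives of $h_a$ are annihilated by $\mathcal L$. The product rule therefore gives

$$
\mathcal L\,\Phi[e_1,\dots,e_j]=\sum_e\Phi[e_1,\dots,e_j,e]. \tag{4.1}
$$

Define

$$
F_j(s)=\mathbb E\sum_{e_1,\dots,e_j\text{ neutral}}\Phi[e_1,\dots,e_j],\qquad
R(s)=\mathbb E\,\mathbf 1\{\Lambda\le K^2\}\sum_{\substack{\{a,b\}\text{ close}\\ a,b\text{ typical}}}\Phi[\{a,b\}].
$$

Thus $F_0=\mathbb E\Phi$.

**Lemma 9.** *We have $R\ge0$ and $F_0'+F_1=-R+\mathrm{negl}$. For $j\le k+1$,*

$$
|F_j|\lesssim(\varepsilon/\sigma^2)^j,\qquad |F_j'+F_{j+1}|\lesssim(\varepsilon/\sigma^2)^jR+\mathrm{negl}.
$$

*Proof.* We have $\Phi[\{a,b\}]=\Phi\,p_a^{(1)}p_b^{(1)}\,v_a\cdot v_b/(h_ah_b)$. For a close typical pair, (3.4) and (3.5) give

$$
\sigma^{-2}\Phi\,q_{ab}p_ap_b\lesssim\Phi[\{a,b\}]\lesssim\sigma^{-2}\Phi\,q_{ab}p_ap_b. \tag{4.2}
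$$

In particular $R\ge0$.

By (3.1) and (4.1), $-(F_j'+F_{j+1})$ is the expected sum of $\Phi[e_1,\dots,e_j,e]$ over neutral $e_1,\dots,e_j$ and non-neutral $e$. After discarding, all indices are typical, $\Lambda\le K^2$, and $e=\{a,b\}$ is close. For $j=0$ this leaves exactly $R$.

In general, Lemma 8 bounds each term by $\tilde O\big((\varepsilon/\sigma^2)^j\sigma^{-2}q_{ab}\Phi\prod p_c\big)$, the product being over the distinct indices involved. For fixed $a,b$, summing this product over $e_1,\dots,e_j$ gives at most $p_ap_b(2+\Lambda)^{2j}\lesssim p_ap_b$. Now use (4.2). The same argument without the edge $e$ bounds $F_j$. ∎

### 4.2 The Jensen gap controls the close pairs

Let $\chi(u)=e^{-u}-1+u$, so that $\chi(u)\ge c\min(u^2,|u|)$. Define

$$
D=\mathbb E\chi(\Lambda-\lambda)\big|_{s=\ell}\ \ge0 .
$$

By (3.1), $\frac d{ds}\mathbb E\chi(\Lambda-\lambda)=-\frac12\mathbb E\chi''(\Lambda-\lambda)|\nabla\Lambda|^2$. The same identity holds for the convex function $\sqrt{1+u^2}-1\le C\chi(u)$, whose second derivative is $(1+u^2)^{-3/2}$. Hence $\mathbb E\chi(\Lambda-\lambda)\le D$ for $s\ge\ell$, and

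$$
\int_\ell^{T/2}\mathbb Ee^{-\Lambda}|\nabla\Lambda|^2\,ds\le2e^{-\lambda}D,\qquad
\int_\ell^{T/2}\mathbb E\,\mathbf 1\{\Lambda\le2K^2\}|\nabla\Lambda|^2\,ds\lesssim D. \tag{4.3}
$$

We have $|\Phi-e^{-\Lambda}|\le\sum_ap_a^2$. For $s\ge\ell$ this has negligible mean, by (3.6) and Lemma 7(a). Since $\mathbb Ee^{-\Lambda}=e^{-\lambda}(1+\mathbb E\chi(\Lambda-\lambda))$, we obtain

$$
F_0(\ell)=e^{-\lambda}(1+D)+\mathrm{negl},\qquad |F_0(s)-F_0(\ell)|\le e^{-\lambda}D+\mathrm{negl}\quad(s\ge\ell). \tag{4.4}
$$

**Lemma 10.** $\displaystyle\int_\ell^{\ell+1/\varepsilon}R(s)\,ds\lesssim e^{-\lambda}D+\delta$.

*Proof.* In this proof pairs are ordered and $a=b$ is allowed; diagonal pairs are close. We work on $I=[\ell,\ell+k\tau]$, where $\tau=C_0/\varepsilon$ and the constant $C_0\ge1$ is chosen below. For large $d$ we have $I\subset[\ell,T/2]$, and $\sigma=1$ on $I$. Put

$$
J=\sum_{\substack{(a,b)\text{ close}\\a,b\text{ typical}}}q_{ab}\,p_ap_b .
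$$

Expand $|\nabla\Lambda|^2=\sum_{a,b}\nabla p_a\cdot\nabla p_b$ and discard. By (3.4) and (3.6), close pairs contribute at least $cJ$ and neutral pairs at least $-C\varepsilon\Lambda^2$. Thus, up to a function of negligible $L^1$ norm,

$$
J\lesssim|\nabla\Lambda|^2+\varepsilon\qquad\text{on }\{\Lambda\le2K^2\}. \tag{4.5}
$$

*Step 1: a truncated second moment.* Choose a smooth $\psi$ with $0\le\psi\le1$, equal to $1$ on $[0,K^2]$ and to $0$ on $[2K^2,\infty)$, with $|\psi'|,|\psi''|\le1$. Put $Y^j_{ab}=\langle\nabla^jp_a,\nabla^jp_b\rangle$ and

$$
U_j=\mathbb E\,\psi(\Lambda)\sum_{\text{close}}Y^j_{ab},\qquad V_j=\mathbb E\,\psi(\Lambda)\sum_{\text{neutral}}Y^j_{ab}.
$$

Then $U_0+V_0=\mathbb E\psi(\Lambda)\Lambda^2+\mathrm{negl}$. Considering $\Lambda\le K^2$ and $\Lambda>K^2$ separately gives

$$
\big|\psi(\Lambda)\Lambda^2-\lambda^2-2\lambda(\Lambda-\lambda)\big|\lesssim\chi(\Lambda-\lambda).
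$$

Therefore

$$
U_0+V_0=\lambda^2+\tilde O(D+\delta)\quad\text{on }I. \tag{4.6}
$$

*Step 2: its evolution.* We have

$$
\mathcal L\big(\psi(\Lambda)Y^j_{ab}\big)=\psi\,Y^{j+1}_{ab}+\psi'\,\nabla\Lambda\cdot\nabla Y^j_{ab}+\tfrac12\psi''\,|\nabla\Lambda|^2\,Y^j_{ab}.
$$

In the last two terms expand $\nabla\Lambda=\sum_c\nabla p_c$ and discard. Each remaining term is a contraction as in Lemma 8, with $j$ edges $ab$ and one further edge.

For neutral $(a,b)$, the $j$ edges contribute $O(\varepsilon^j)$. Summing over the two ends of the further edge contributes $O(J+\varepsilon\Lambda^2)$. Each other vertex contributes at most $\Lambda$. For $j=0$ the same estimate applies to close $(a,b)$. Hence, for $j<k$,

$$
U_0'=-U_1+\tilde O(\eta),\qquad V_j'=-V_{j+1}+\tilde O(\varepsilon^j\eta), \tag{4.7}
$$

where

$$
\eta(s)=\mathbb E\,\mathbf 1\{K^2\le\Lambda\le2K^2\}(J+\varepsilon)+\mathrm{negl}.
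$$

We have $\mathbb P(\Lambda\ge K^2)\le CD$ and $\varepsilon|I|=O(1)$. So (4.3) and (4.5) give

$$
\int_I\eta\,ds\lesssim D+\delta. \tag{4.8}
$$

*Step 3: a finite difference.* Let $\mathsf Du(s)=u(s)-u(s+\tau)$. By discarding, (3.4) and (3.6),

$$
U_1\ge c\,\mathbb E\psi(\Lambda)J-\mathrm{negl}\ge c\varepsilon U_0-\mathrm{negl}. \tag{4.9}
$$

Choose $C_0$ so that $e^{-cC_0}\le2^{-k-1}$. Grönwall's inequality and (4.7)–(4.9) give

$$
0\le U_0(\ell+i\tau)\le2^{-k-1}U_0(\ell)+\tilde O(D+\delta)\qquad(1\le i\le k).
$$

Consequently

$$
\mathsf D^kU_0(\ell)\ge\tfrac12U_0(\ell)-\tilde O(D+\delta). \tag{4.10}
$$

For the neutral pairs, (4.7) and (4.8) give

$$
\mathsf DV_j(s)=\int_0^\tau V_{j+1}(s+u)\,du+\tilde O\big(\varepsilon^j(D+\delta)\big).
$$

By discarding and the second part of Lemma 8, $V_k\ge-\tilde O(d^{-k/2})$. We also have $\varepsilon\tau=C_0$ and $\tau^kd^{-k/2}\le\delta$. Iterating $k$ times yields

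$$
\mathsf D^kV_0(\ell)=\int_{[0,\tau]^k}V_k\Big(\ell+\sum_iu_i\Big)du+\tilde O(D+\delta)\ \ge\ -\tilde O(D+\delta). \tag{4.11}
$$

By (4.6), $\mathsf D^k(U_0+V_0)(\ell)=\tilde O(D+\delta)$. Comparing with (4.10) and (4.11) shows that $U_0(\ell)\lesssim D+\delta$. Integrating the first equation of (4.7), and using $U_0\ge0$ and (4.9), we conclude that

$$
\int_I\mathbb E\,\psi(\Lambda)J\,ds\lesssim D+\delta. \tag{4.12}
$$

*Step 4: restoring the weight.* By (4.2), $R\lesssim\mathbb E\,\psi(\Lambda)e^{-\Lambda}J$. By (4.12), the region $\Lambda\ge\lambda-1$ contributes $\tilde O(e^{-\lambda}D+\delta)$ to the time integral.

On the region $\Lambda<\lambda-1$ use (4.5). The gradient term is controlled by the first bound in (4.3). For the other term, note that $e^{-u}\le4\chi(u)$ when $u\le-1$. Hence $\mathbb Ee^{-\Lambda}\mathbf 1\{\Lambda<\lambda-1\}\le4e^{-\lambda}D$, and $\varepsilon|I|=O(1)$ completes the proof. ∎

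### 4.3 Polynomial extrapolation

Define

$$
\Theta_u(s)=\sum_{j=0}^k\frac{(s-u)^j}{j!}F_j(s),\qquad P(u)=\Theta_u(\ell).
$$

Then $P$ is a polynomial of degree at most $k$, $P(\ell)=F_0(\ell)$, and

$$
\Theta_u'(s)=\sum_{j=0}^k\frac{(s-u)^j}{j!}\big(F_j'+F_{j+1}\big)-\frac{(s-u)^k}{k!}F_{k+1}. \tag{4.13}
$$

*Short times.* Take $u=0$ and $s_0\le s\le\ell$. Then $s/\sigma^2\le\ell\lesssim1$, so Lemma 9 gives

$$
\Theta_0'=-\big(1-\tilde O(\varepsilon)\big)R+\tilde O(\varepsilon^{k+1}/s)\le\tilde O(\varepsilon^{k+1}/s).
$$

Since $\log(\ell/s_0)\lesssim1$, integration gives $\Theta_0(s_0)\ge P(0)-\tilde O(\delta)$.

For $j\ge1$, discarding, Lemma 8 and Lemma 7(c) give $s_0^j|F_j(s_0)|\lesssim\delta$. Writing $W=x+\sqrt{s_0}\,g$ and using Lemma 7(a,c),

$$
\Big|\mathbb P\Big(W\notin\bigcup_aB_a\Big)-F_0(s_0)\Big|\le\sum_a\mathbb E\big|\mathbf 1_{B_a}(W)-p_a\big|=2\sum_a\mathbb Ep_ah_a\lesssim\delta .
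$$

Therefore

$$
\mathbb P\Big(W\notin\bigcup_aB_a\Big)\ge P(0)-\tilde O(\delta). \tag{4.14}
$$

*Long times.* Put $S=\varepsilon^{-1/2}=d^{1/16}$. For $\ell\le u\le\ell+S$, integrate (4.13) from $\ell$ to $u$. Since $\Theta_u(u)=F_0(u)$, Lemmas 9 and 10 give

$$
|F_0(u)-P(u)|\lesssim\int_\ell^{\ell+S}R\,ds+(\varepsilon S)^{k+1}\lesssim e^{-\lambda}D+\delta .
$$

By (4.4), it follows that $|P(u)-P(\ell)|\lesssim e^{-\lambda}D+\delta$ on $[\ell,\ell+S]$.

All norms on polynomials of degree at most $k$ are equivalent. So the coefficients of $z\mapsto P(\ell+Sz)-P(\ell)$ are $\tilde O(e^{-\lambda}D+\delta)$, and its constant term is zero. Evaluating at $z=-\ell/S$ gives

$$
|P(0)-P(\ell)|\lesssim S^{-1}(e^{-\lambda}D+\delta).
$$

Combining this with (4.4) and (4.14), for large $d$,

$$
\mathbb P\Big(W\notin\bigcup_aB_a\Big)\ge e^{-\lambda}+\big(1-\tilde O(d^{-1/16})\big)e^{-\lambda}D-\tilde O(\delta)\ge e^{-\lambda}-d^{-M}.
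$$

This proves Proposition 5, and hence Theorem 1. ∎

## 5. Quantization

**Proof of Theorem 2.** We may assume $M\ge1$ and $H(\hat X)<\infty$. Let $\hat X$ take the value $c_a$ with probability $m_a>0$. Put

$$
n=e^{H(\hat X)},\quad \theta=\alpha/d\le1,\quad \Gamma_0=\Gamma(1+\theta)\le1,\quad b=\theta\Gamma_0,\quad w_a=b\log(nm_a).
$$

Then $\sum_am_aw_a=0$. Define the bounded periodic function

$$
u(x)=\min_{a,\ z\in\mathbb Z^d}\Big[\big(n\kappa_d|x-c_a-z|^d\big)^\theta-w_a\Big].
$$

We have $(n\kappa_d)^\theta\,\mathbb E|X-\hat X|^\alpha\ge\mathbb Eu(X)$. It suffices to prove $\mathbb Eu(X)\ge\Gamma_0-O(d^{-M-1})$.

Put $\lambda_0(t)=t_+^{1/\theta}$. The set $\{u\le t\}$ is the union of a periodic family of balls, finitely many per period, of density

$$
\lambda(t)=\sum_am_ae^{-w_a/b}\lambda_0(t+w_a)=\Gamma_0^{1/\theta}e^{(t-\Gamma_0)/b}\sum_am_a\big(y_ae^{1-y_a}\big)^{1/\theta},
$$

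where $y_a=(t+w_a)_+/\Gamma_0$. Let $t_1=\Gamma_0+bK^2$. We claim that

$$
\mathbb P(u(X)>t)-e^{-\lambda_0(t)}\ge e^{-\lambda_0(t)}\big(\lambda_0(t)-\lambda(t)\big)-E(t),\qquad \int_{\mathbb R}E=O(d^{-M-1}). \tag{5.1}
$$

- For $t\le0$, the union bound gives (5.1) with $E=0$.
- For $0<t\le t_1$, the balls with $|y_a-1|>1/2$ have total density at most $e^{K^2-cd}$. The other radii differ by a factor at most $3^{1/\alpha}$. Theorem 1(a) gives $\mathbb P(u(X)>t)\ge e^{-\lambda(t)}-2d^{-M-1}$, and convexity of the exponential gives (5.1).
- For $t>t_1$, take $E=(1+\lambda_0)e^{-\lambda_0}$. Its integral is negligible because $\lambda_0(t_1)\ge e^{K^2/2}$.

Integrate (5.1) over $\mathbb R$. Since $\int_0^\infty e^{-\lambda_0}=\Gamma_0$,

$$
\mathbb Eu(X)-\Gamma_0\ge\Psi(0)-\sum_am_a\Psi(w_a)-O(d^{-M-1}),\qquad \Psi(w)=e^{-w/b}\int_{\mathbb R}e^{-\lambda_0(t)}\lambda_0(t+w)\,dt.
$$

The function $\lambda_0$ is both convex and log-concave. By Prékopa's theorem on marginals, $\Psi$ is log-concave. Moreover,

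$$
\Psi'(0)=\int e^{-\lambda_0}\lambda_0'-\frac1b\int e^{-\lambda_0}\lambda_0=1-\frac{\theta\Gamma_0}{b}=0 .
$$

Thus $\Psi(w)\le\Psi(0)$ for all $w$, which finishes the proof. ∎

**Proof of Corollary 3.** The expansion is Theorem 2 with $\alpha=2$. Every lattice has normalized second moment at least $G_d$, and Ordentlich's theorem quoted in §1 gives the matching upper bound.

Let $\Sigma$ be the regular $d$-simplex of edge $\sqrt2$, and let $\omega_d$ be its normalized solid angle at a vertex. The Conway–Sloane bound is

$$
CS_d=\frac{d+3-2H_{d+2}}{d(d+1)}\Big(\frac{(d+1)\,\omega_d}{|\Sigma|}\Big)^{2/d},\qquad H_m=\sum_{i\le m}\frac1i .
$$

(In [4] it is written using $|\Sigma|=\sqrt{d+1}/d!$ and $\omega_d=2^{-d}d!\,f_d(d)$, with $f_d$ Schläfli's function.)

Let $\xi\in\mathbb R^d$ be the barycentric coordinates of a uniform point on a facet of $\Sigma$. That point is at distance $(1+|\xi|^2)^{1/2}$ from the opposite vertex. Intersecting $\Sigma$ with the unit ball at this vertex gives

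$$
\omega_d\kappa_d=|\Sigma|\;\mathbb E(1+|\xi|^2)^{-d/2}.
$$

The Dirichlet moments are

$$
\mathbb E|\xi|^2=\frac2{d+1},\qquad \mathbb E|\xi|^4=\frac{4(d+5)}{(d+1)(d+2)(d+3)},
$$

so $\operatorname{Var}|\xi|^2=O(d^{-3})$. The second derivative of $(1+y)^{-d/2}$ is $O(d^2)$ for $y\ge0$. By Taylor's formula, $\mathbb E(1+|\xi|^2)^{-d/2}=e^{-1}+O(1/d)$. Hence

$$
\begin{aligned}
\log\big(d\kappa_d^{2/d}CS_d\big)&=\log\Big(1-\frac{2(H_{d+2}-1)}{d+1}\Big)+\frac2d\big(\log(d+1)-1\big)+O(d^{-2})\\
&=-\frac{2\gamma}d-\frac{2\log^2d}{d^2}+O\Big(\frac{\log d}{d^2}\Big).
\end{aligned}
$$

Theorem 2 gives $\log(d\kappa_d^{2/d}G_d)=-2\gamma/d+O(d^{-2})$. Therefore $G_d>CS_d$ for large $d$. ∎

## 6. Caps and Gaussian codes

For large $d$ and $N\ge\exp(d^{1/3})$, any $N$ caps of common measure $\mu$ on $S^d$ cover at most

$$
1-(1-\mu)^N+d^{-M}. \tag{6.1}
$$

If their radius $\theta$ is at most $\arctan d^{1/3}$, this follows from Theorem 1(b). Otherwise $\cos\theta\le d^{-1/3}$, so $\mu\ge\exp(-(\frac12+o(1))d^{1/3})$ and $(1-\mu)^N$ is negligible.

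**Proof of Theorem 4.** (a) Random caps give the lower bound, and (6.1) gives the upper bound when $N\ge\exp(d^{1/3})$.

For smaller $N$, define $t$ by $Q(t)=1/N$, so $t^2\le2d^{1/3}$. By [7, Lemma 2], the cap radius satisfies $\sqrt{d+1}\cos\theta=t+o(1/t)$. Let $c_i$ be the centres and $g\sim N(0,I_{d+1})$. With probability $1-o(1)$ we have $|g|=\sqrt{d+1}\,(1+O(d^{-2/5}))$. The uncovered measure is therefore at least $\mathbb P(\max_ig\cdot c_i\le t')-o(1)$, for some $t'=t-o(1/t)$.

Mulgund's theorem [8, Theorem 1.1] states that

$$
\mathbb P\big(\max_ig\cdot c_i\le t'\big)\ge\mathbb P\Big(\sqrt{\tfrac N{N-1}}\,\max_i(Z_i-\bar Z)\le t'\Big),
$$

where $Z_1,\dots,Z_N$ are independent standard normals with average $\bar Z$. The right side tends to $1/e$.

(b) Let $\phi_n$ be the noise density. Optimal decoding succeeds with probability $N^{-1}\int\max_i\phi_n(y-c_i)\,dy$.

On the sphere $|y|=r$, the sets $\{\phi_n(y-c_i)>z\}$ are congruent caps. Let $\mu(r,z)$ be their common measure and $A(r,z)$ the measure of their union. Polar coordinates and the layer-cake formula give a measure $m$ in $(r,z)$, independent of the code, such that $\int\mu\,dm=1$ and the success probability is $N^{-1}\int A\,dm$.

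For the random ensemble, $A$ has mean $1-(1-\mu)^N\ge N\mu-(N\mu)^2$. For any code, $A\le N\mu$ and (6.1) give

$$
A-\big(1-(1-\mu)^N\big)\le\min\big\{(N\mu)^2,\ n^{-2M}\big\}\le N\mu\,n^{-M}.
$$

Integrating against $dm/N$ proves the claim.

(c) Except with negligible probability, $|X|^2\ge n(1+D_0)/2$. Condition on such a value of $|X|$. Each distortion ball meets the corresponding sphere in a cap, possibly empty, with $\theta<\pi/2$ and $\sin^2\theta\le2D_0/(1+D_0)<1$. Let $\lambda$ be the total measure of these caps.

A cap has measure at most $\sin^{n-1}\theta$, so those with $\sin\theta\le e^{-R_0-1}$ have negligible total measure. Theorem 1(b) applies to the others. The conditional excess-distortion probability is therefore at least $e^{-\lambda}-n^{-M-1}$.

Now draw each of $N$ independent codewords by choosing a word of the given codebook uniformly and rotating it uniformly. This ensemble has conditional excess-distortion probability $(1-\lambda/N)^N\le e^{-\lambda}$. Averaging over $|X|$ finishes the proof. ∎
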